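# Reproducing kernels and formal degrees for the discrete series of semisimple symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Basic concepts. 3. The reproducing kernels. 4. Formal degrees. 5. Harish-Chandra series, walls and estimates. 6. Integration over a chamber. 7. The heat kernel and its point spectrum. 8. Norms, and the group as a symmetric space.

## 1. Introduction

The discrete series for a semisimple symmetric space $X=G/H$ was constructed by M. Flensted-Jensen [FJ] for most values of the parameter, and was described completely by T. Oshima and T. Matsuki [OM].

These results determine the discrete part of $L^2(X)$ as a module, but they do not give its inner product: square integrability is derived from estimates, and the integrals are not evaluated. The Plancherel theorems of [De] and [BS2] leave the same question open, since there the inner products on the discrete series enter as data. For a group the answer is Harish-Chandra's formula for the formal degree.

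In this paper we answer the question for every semisimple symmetric space with $G$ linear and $H$ connected. We give a closed formula for the orthogonal projection onto each discrete series representation, on every $K$-type. In particular, the Flensted-Jensen function $\psi_\lambda$, attached to a $K$-type $\tau$ of highest weight $\mu$, satisfies
$$
\int_X|\psi_\lambda(x)|^2\,dx=\frac{\kappa}{\kappa_c}\cdot\frac{c(\lambda)}{c_c(\mu+\rho_c)\,\dim\tau}.
$$
Here $c$ and $c_c$ are the Gindikin–Karpelevich products for the Riemannian forms of $G/H$ and $K/K\cap H$, and $\kappa,\kappa_c$ are volume constants. The formula for the projections also covers the singular discrete series, which contain no Flensted-Jensen function.

Earlier results concern special classes of spaces: groups [HC], [HS], compact spaces [Vr], spaces of rank one (see for instance [Fa], [DP]), and the spaces $G_{\mathbb C}/G_{\mathbb R}$ [Ha]. Closest to ours is the work of B. Krötz [Kr], who expressed the formal dimension of the holomorphic discrete series in terms of a $c$-function. To our knowledge no formula valid for all $X$ has been available, even for the norm of $\psi_\lambda$.

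Our method has a parallel in the paper [BS1] of E. P. van den Ban and H. Schlichtkrull. They treat a group as a symmetric space for its square, so that Eisenstein integrals become two-sided integrals attached to $P\times\bar P$. After division by a $C$-function, their Paley–Wiener estimate is required on one closed chamber only. We work with the heat kernel of the Riemannian dual of $X$. The normalized expansion of this kernel is regular on a closed chamber, and the spectral variable never has to leave that chamber. For this reason singular parameters need no separate treatment. The passage from convolution on the dual space to operators on $X$ comes from [BFS]. The contour argument is an elementary relative of the residue calculus of Langlands and Arthur, as developed in [BS2].

The paper is organized as follows. Section 2 recalls the duality and the classification of the discrete series. The main result, Theorem 3.3, is formulated in Section 3, and its consequences for norms in Section 4. The remaining sections contain the proofs. Section 5 estimates the normalized Harish-Chandra series up to the walls. Section 6 integrates the heat kernel over a chamber, and Section 7 compares the outcome with the spectral theorem. In the final section we derive the norm formulas. For a group they reduce to the formulas of Harish-Chandra and Blattner.

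## 2. Basic concepts

Let $G_{\mathbb C}$ be a connected complex semisimple Lie group and $\mathfrak g$ a real form of its Lie algebra. Let $\sigma\neq1$ be an involution of $\mathfrak g$ and $\theta$ a Cartan involution commuting with it. We write $\mathfrak g=\mathfrak h\oplus\mathfrak q=\mathfrak k\oplus\mathfrak p$ for the eigenspace decompositions, and put $\mathfrak l=\mathfrak k\cap\mathfrak h$, $\mathfrak s=\mathfrak p\cap\mathfrak q$ and
$$
\mathfrak k^d=\mathfrak l+i(\mathfrak p\cap\mathfrak h),\quad
\mathfrak h^d=\mathfrak l+i(\mathfrak k\cap\mathfrak q),\quad
\mathfrak p^d=\mathfrak s+i(\mathfrak k\cap\mathfrak q),\quad
\mathfrak g^d=\mathfrak k^d+\mathfrak p^d .
$$
Roman capitals denote the associated analytic subgroups of $G_{\mathbb C}$. Then $K\cap H=K^d\cap H^d=L$.

Let $X=G/H$ and $X^d=G^d/K^d$, and denote both base points by $o$. All metrics come from a fixed positive multiple of the Killing form. The space $X^d$ is Riemannian of the noncompact type. The involutions $\sigma$ and $\theta$ act on it as isometries, $\sigma$ being the symmetry at $o$.

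We regard $X_0=\exp\mathfrak s\cdot o$ as a submanifold of both spaces. The natural maps $K\times_L\mathfrak s\to X$ and $H^d\times_L\mathfrak s\to X^d$ are diffeomorphisms with the same Jacobian,
$$
j(Y)=\det\big(\cosh\operatorname{ad}Y|_{\mathfrak k\cap\mathfrak q}\big)\,
\det\Big(\frac{\sinh\operatorname{ad}Y}{\operatorname{ad}Y}\Big|_{\mathfrak s}\Big).
$$
Compact groups are given mass one. On $X$ we use the invariant measure $dx=j(Y)\,dY\,dk$. On $X^d$ and $H^d/L$ we use the Riemannian measures, and these fix the Haar measures of $G^d$ and $H^d$.

Let $(\tau,V_\tau)$ be a finite dimensional unitary representation of $K$. It extends holomorphically to $K_{\mathbb C}\supset H^d$, and $\tau(\sigma h)^*=\tau(h)^{-1}$ for $h\in H^d$. Let $C^\infty(X:\tau)$ and $L^2(X:\tau)$ be the spaces of smooth, respectively square integrable, functions $f:X\to V_\tau$ with $f(kx)=\tau(k)f(x)$. For such $f$ we define $f^d:X^d\to V_\tau$ by
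$$
f^d(hx)=\tau(h)f(x)\qquad(h\in H^d,\ x\in X_0).
$$
By [FJ], §2, the map $f\mapsto f^d$ intertwines the invariant differential operators of $X$ and $X^d$. Taken componentwise, it defines an injective $\mathfrak g_{\mathbb C}$-equivariant map on the $K$-finite smooth functions on $X$.

By the *kernel* of an operator $T$ on $L^2(X:\tau)$ we mean the $L\times L$-equivariant function $\mathcal K:X_0\times X_0\to\operatorname{End}(V_\tau)$ with
$$
Tf(x)=\int_{\mathfrak s}\mathcal K(x,\exp Y\cdot o)\,f(\exp Y\cdot o)\,j(Y)\,dY .
$$

By [FJ] and [OM], $X$ has a discrete series if and only if $\operatorname{rank}G/H=\operatorname{rank}K/L$. We assume this from now on. We may then fix a maximal abelian subspace $\mathfrak a$ of $\mathfrak p^d$ that is contained in $\mathfrak h^d$. We identify $\mathfrak a$ with its dual.

Let $\Sigma$ and $\Sigma_c$ be the root systems of $\mathfrak a$ in $\mathfrak g^d$ and $\mathfrak h^d$, with multiplicities $m_\alpha,m^c_\alpha$ and Weyl groups $W,W_c$. Fix a positive system $\Sigma_c^+$, with open chamber $\mathfrak a_c^+$ and weighted half sum $\rho_c$. Let $\Lambda$ be the set of $\Sigma$-regular elements of $\mathfrak a_c^+$.

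Each $\lambda\in\Lambda$ lies in an open chamber $\mathfrak a^+$ for $\Sigma$. In a formula that involves $\lambda$, the positive roots $\Sigma^+$, the simple roots $\Delta$, the half sum $\rho$, the Iwasawa subgroup $N\subset G^d$ and the $c$-function all refer to this chamber. Thus
$$
c(\nu)=c_0\prod_{\alpha\in\Sigma^+,\ \alpha/2\notin\Sigma}
\frac{2^{-\nu_\alpha}\,\Gamma(\nu_\alpha)}
{\Gamma\big(\frac{\nu_\alpha}2+\frac{m_\alpha}4+\frac12\big)\,\Gamma\big(\frac{\nu_\alpha}2+\frac{m_\alpha}4+\frac{m_{2\alpha}}2\big)},
\qquad \nu_\alpha=\frac{\langle\nu,\alpha\rangle}{\langle\alpha,\alpha\rangle},
\tag{2.1}
$$
with $c(\rho)=1$. The function $c_c$ is defined likewise from $\Sigma_c^+$. We put
$$
J=\prod_{\alpha\in\Sigma^+}(e^\alpha-e^{-\alpha})^{m_\alpha},\qquad
J_c=\prod_{\alpha\in\Sigma_c^+}(e^\alpha-e^{-\alpha})^{m^c_\alpha}.
$$
The constants $\kappa,\kappa_c>0$ are defined by the requirement that, in polar coordinates, the Riemannian measures of $X^d$ and $H^d/L$ are $\kappa J(Z)\,dZ\,dk$ and $\kappa_cJ_c(Z)\,dZ\,dk$.

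Let $\Omega$ be the Casimir operator plus $|\rho|^2$. For $\lambda\in\Lambda$ we define a function $e_\lambda$ on $X^d$ by
$$
e_\lambda(n\exp Z\cdot o)=e^{\langle\lambda+\rho,Z\rangle}\qquad(n\in N,\ Z\in\mathfrak a).
$$
Then $\Omega e_\lambda=|\lambda|^2e_\lambda$. Let $M$ be the centralizer of $\mathfrak a$ in $K^d$. We denote by $\mathcal E_\lambda$ the space of Poisson transforms
$$
x\mapsto\int_{K^d/M}e_\lambda(k^{-1}x)\,T(k)\,dk
$$
of distributions $T$ supported in $LM/M$.

**Lemma 2.1.** *The spaces $\mathcal E_\lambda$, $\lambda\in\Lambda$, are invariant under $H^d$ and $\mathfrak g_{\mathbb C}$, and their sum is direct.*

*Proof.* The Poisson transform is equivariant. By the Iwasawa decomposition of $H^d$, the set $LM/M$ is an $H^d$-orbit in the flag manifold of $G^d$. This gives the invariance.

The invariant differential operators separate the $W$-orbits, so it remains to consider parameters in a single orbit. For these the Poisson transforms are one and the same map on the flag manifold. This map is injective because the parameter is dominant [He2]. Finally, suppose that $k\in L$ conjugates the minimal parabolic subgroup of $\lambda$ to that of $\lambda'\in W\lambda$. Then $k$ normalizes $\mathfrak a$, so $\lambda'\in W_c\lambda$ and hence $\lambda'=\lambda$. Distinct parameters therefore have disjoint supports. $\square$

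We define
$$
\mathcal H_\lambda(\tau)=\{f\in C^\infty(X:\tau)\mid f^d\in\mathcal E_\lambda\otimes V_\tau\}.
$$
Let $\mathcal H_\lambda$ be the $(\mathfrak g,K)$-module spanned by the components of these functions, as $\tau$ varies.

**Theorem 2.2** (Oshima and Matsuki [OM]). *Each $\mathcal H_\lambda$, $\lambda\in\Lambda$, is contained in $L^2(X)$. The sum of these spaces is dense in the discrete part of $L^2(X)$.*

By a theorem of Vogan [Vo], each $\mathcal H_\lambda$ is irreducible or zero. The proofs of our theorems use only the first assertion of Theorem 2.2.

## 3. The reproducing kernels

Let $\lambda\in\Lambda$, and let $\mathcal V_\lambda$ be the real $\mathfrak g^d$-module generated by $e_\lambda$ under the left regular action. It is a quotient of a scalar generalized Verma module. It is the direct sum of finite dimensional spaces $\mathcal V_{\lambda,\beta}$ of $\mathfrak a$-weight $-\lambda-\rho-\beta$, for $\beta\in\mathbb N\Delta$. Let $u\mapsto u^*$ be the anti-involution of $U(\mathfrak g^d)$ with $Y^*=-\sigma Y$ on $\mathfrak g^d$.

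**Lemma 3.1.** *There is a unique symmetric bilinear form on $\mathcal V_\lambda$ with $(e_\lambda,e_\lambda)=1$ and $(uf,f')=(f,u^*f')$. It is nondegenerate, and the weight spaces are mutually orthogonal.*

*Proof.* These are the properties of the Shapovalov form of an irreducible highest weight module, so it suffices to prove irreducibility. A nonzero proper submodule would contain a nonzero $\mathfrak n$-fixed vector in some $\mathcal V_{\lambda,\beta}$ with $\beta\ne0$. This vector is a multiple of the function $n\exp Z\cdot o\mapsto e^{\langle\lambda+\beta+\rho,Z\rangle}$. Its $\Omega$-eigenvalue is then $|\lambda+\beta|^2>|\lambda|^2$, which is impossible. $\square$

Choose bases $(f_i)$ and $(f^i)$ of $\mathcal V_{\lambda,\beta}$ that are dual for this form, and put
$$
Q_{\lambda,\beta}(x,y)=\sum_if_i(x)\,f^i(\sigma y)\qquad(x,y\in X^d).
$$
In particular, $Q_{\lambda,0}(x,y)=e_\lambda(x)e_\lambda(\sigma y)$ is the Poisson kernel of $G^d\times G^d$ for a pair of opposite parabolic subgroups. We define Hermitian endomorphisms $\tau_\xi$ of $V_\tau$, almost all zero, by
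$$
J_c(Z)\,\tau(\exp Z)=\sum_{\xi\in\mathfrak a}e^{\langle\xi,Z\rangle}\,\tau_\xi\qquad(Z\in\mathfrak a).
\tag{3.1}
$$

**Definition 3.2.** For $\lambda\in\Lambda$ and $x,y\in X^d$ we put
$$
\mathcal K_\lambda(x,y)=\frac{\kappa_c}{\kappa\,c(\lambda)}\sum_{\beta\in\mathbb N\Delta}\ \int_{L\times L}
Q_{\lambda,\beta}(k^{-1}x,l^{-1}y)\;\tau(k)\,\tau_{\lambda+\rho+\beta}\,\tau(l)^{-1}\,dk\,dl .
$$

For fixed $\tau$ only finitely many pairs $(\lambda,\beta)$ contribute. We can now formulate the main result.

**Theorem 3.3.** *Let $\tau$ be a finite dimensional unitary representation of $K$. The spaces $\mathcal H_\lambda(\tau)$, $\lambda\in\Lambda$, are mutually orthogonal in $L^2(X:\tau)$. The orthogonal projection onto $\mathcal H_\lambda(\tau)$ has the kernel $\mathcal K_\lambda|_{X_0\times X_0}$. Moreover, $\mathcal K_\lambda(hx,y)=\tau(h)\mathcal K_\lambda(x,y)$ for $h\in H^d$.*

The proof will be completed in Section 7.

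## 4. Formal degrees

Let $\lambda\in\Lambda$, and suppose first that $\mu=\lambda+\rho-2\rho_c$ is the highest $\mathfrak a$-weight of an irreducible representation $\tau$ of $K$ with a nonzero $L$-fixed vector. The Flensted-Jensen function $\psi_\lambda\in\mathcal H_\lambda$ is then determined by
$$
\psi_\lambda^d(x)=\int_Le_\lambda(k^{-1}x)\,dk .
$$
It satisfies $\psi_\lambda(o)=1$.

**Theorem 4.1.** *Under this assumption,*
$$
\|\psi_\lambda\|^2_{L^2(X)}=\frac{\kappa\,c(\lambda)}{\kappa_c\,c_c(\mu+\rho_c)\,\dim\tau}.
$$

For general $\lambda$ there is no preferred vector in $\mathcal H_\lambda$. The role of the formal degree is then played by the norm of the evaluation at $o$ on the $K$-types. To describe it we need the Harish-Chandra series of $X^d$, which we index by its rate of decay:
$$
\Phi_\nu=\sum_{\beta\in\mathbb N\Delta}\Gamma_\beta(\nu)\,e^{-\nu-\rho-\beta},\qquad\Gamma_0=1 .
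$$
This is the eigenfunction of the radial part of $\Omega$ with eigenvalue $\langle\nu,\nu\rangle$. Its coefficients are rational functions of $\nu$, determined by Harish-Chandra's recursion. We write $\operatorname{CT}$ for the coefficient of $e^0$ in a series of exponentials.

**Theorem 4.2.** *Let $\lambda\in\Lambda$. Let $\tau$ be irreducible with an $L$-fixed unit vector $v_L$, and put $\chi_\tau(Z)=\langle\tau(\exp Z)v_L,v_L\rangle$. If $(\phi_m)$ is an orthonormal basis of the $\tau^\vee$-isotypic component of $\mathcal H_\lambda\subset L^2(X)$, then*
$$
\sum_m|\phi_m(o)|^2=\frac{\kappa_c\,\dim\tau}{\kappa\,c(\lambda)}\;\operatorname{CT}\big[\chi_\tau\,J_c\,\Phi_\lambda\big].
$$
*In particular, $\mathcal H_\lambda\neq0$ if and only if one of these constant terms is nonzero.*

Both theorems are deduced from Theorem 3.3 in Section 8.

## 5. Harish-Chandra series, walls and estimates

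In this section and the next we fix a chamber $\mathfrak a^+$. For the theory of the spherical functions $\varphi_\nu$ on $G^d$ we refer to [GV] and [He1], Ch. IV. For generic $\nu\in\mathfrak a_{\mathbb C}$ the series $\Phi_{w\nu}(Z)$, $w\in W$, converge for $\operatorname{Re}Z\in\mathfrak a^+$ and satisfy the same radial equations as $\varphi_{-\nu}$. Moreover,
$$
\frac{\varphi_{-\nu}(\exp Z)}{c(\nu)c(-\nu)}=\sum_{w\in W}\frac{\Phi_{w\nu}(Z)}{c(w\nu)} .
\tag{5.1}
$$

Let $\phi$ be a smooth $K^d$-biinvariant function and let $u,u'\in U(\mathfrak g^d)$. We write $\phi_{u,u'}(Z)$ for the derivative of $\phi(x\exp Z\,y)$ at $x=y=e$, by $u$ in $x$ and by $u'$ in $y$. Then
$$
\begin{aligned}
&\phi_{Yu,u'}=\phi_{u,u'Y}=0&&(Y\in\mathfrak k^d),\\
&\phi_{uY,u'}=e^{-\alpha}\phi_{u,Yu'}&&(Y\in\mathfrak g^d_\alpha,\ \alpha\in\Sigma\cup\{0\}),\\
&\phi_{u,Yu'}=\partial(Y)\phi_{u,u'}&&(Y\in\mathfrak a).
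\end{aligned}
\tag{5.2}
$$
Let $\mathcal R$ be the unital algebra generated by the functions $e^{-\alpha}$ and $(1-e^{-2\alpha})^{-1}$, for $\alpha\in\Sigma^+$. The rules (5.2) alone imply that
$$
\phi_{u,u'}=D_{u,u'}\,\phi_{1,1}\quad\text{on }\mathfrak a^+,
$$
for a differential operator $D_{u,u'}$ with coefficients in $\mathcal R$ that does not depend on $\phi$. Indeed, the Iwasawa decomposition reduces us to $u=1$. One then argues by induction on the order of $u'$, using
$$
(1-e^{-2\alpha})\,\ph_{1,Yu'}=\phi_{1,[Y+\sigma Y,u']}\qquad(Y\in\mathfrak g^d_\alpha).
$$

We fix $u,u'$ and write
$$
D_{u,u'}\Phi_\nu=\sum_{\beta\in\mathbb N\Delta}\Gamma^{u,u'}_\beta(\nu)\,e^{-\nu-\rho-\beta},\qquad
\Psi(\nu,Z)=c(\nu)^{-1}D_{u,u'}\Phi_\nu(Z).
$$
The next lemma realizes the Harish-Chandra series as a matrix coefficient of a completed highest weight module. This device is known; see [SR].

**Lemma 5.1.** *For $\lambda\in\mathfrak a^+$, the number $\Gamma^{u,u'}_\beta(\lambda)$ is the derivative of $Q_{\lambda,\beta}(x^{-1}o,yo)$ at $x=y=e$, by $u$ in $x$ and by $u'$ in $y$.*

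*Proof.* The form of Lemma 3.1 identifies $\prod_\beta\mathcal V_{\lambda,\beta}$ with the dual of $\mathcal V_\lambda$. Let $v$ be the element with $(v,f)=f(o)$. Then $\mathfrak k^dv=0$ and $v_0=e_\lambda$. The formal series
$$
F_{u,u'}=\sum_\beta\big((u^*v)_\beta,(u'v)_\beta\big)\,e^{-\lambda-\rho-\beta}
$$
satisfy (5.2), so $F_{u,u'}=D_{u,u'}F_{1,1}$.

Applying this to the Casimir element, we see that $F_{1,1}$ satisfies the recursion that defines $\Phi_\lambda$. The divisors $\langle\beta,\beta+2\lambda\rangle$ of the recursion are positive. Hence $F_{1,1}=\Phi_\lambda$, and
$$
\Gamma_\beta^{u,u'}(\lambda)=\sum_i(u^*v,f_i)\,(u'v,f^i)=\sum_i(uf_i)(o)\,(u'^*f^i)(o).
$$
This is the asserted derivative. $\square$

Let $(\omega_\alpha)_{\alpha\in\Delta}$ be the basis dual to $\Delta$. We recall that $\langle\omega_\alpha,\omega_{\alpha'}\rangle\ge0$. For $S\subset\Delta$, let $\mathfrak a_S$ be the space and $C_S$ the closed cone spanned by the $\omega_\alpha$, $\alpha\in S$. We put $\omega_S=\sum_{\alpha\in S}\omega_\alpha$ and
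$$
T_{S,\epsilon}=\{\nu\in\mathfrak a_S+i\mathfrak a\mid\operatorname{dist}(\operatorname{Re}\nu,C_S)<\epsilon\}.
$$
Let $\mathcal O_S$ be the class of functions that are continuous on some $T_{S,\epsilon}$, holomorphic along $\mathfrak a_{S\mathbb C}$, and bounded by $Ce^{C|\nu|}$ for some $C$.

By (2.1) and Stirling's formula, $1/c\in\mathcal O_\Delta$, and $1/c$ vanishes on the boundary of $\mathfrak a^+$. In Gangolli's recursion for the coefficients of $J^{1/2}\Phi_\nu$, the parameter occurs only in the divisors $\langle\beta,\beta+2\nu\rangle$. For small $\epsilon$ their real parts are at least $|\beta|^2/2$ on $T_{\Delta,\epsilon}$. This gives the usual estimate: for each $Z\in\mathfrak a^+$ there are $C,n$ with
$$
|\Gamma^{u,u'}_\beta(\nu)|\le C(1+|\nu|)^ne^{\beta(Z)}\qquad(\nu\in T_{\Delta,\epsilon},\ \beta\in\mathbb N\Delta).
\tag{5.3}
$$

The function $\Psi(\nu,\cdot)$ is in general singular on the walls. We remove these singularities by a partial symmetrization. Let $W^S$ be the pointwise stabilizer of $\mathfrak a_S$ in $W$. It preserves $T_{S,\epsilon}$, and we put
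$$
\Psi_S(\nu,Z)=|W^S|^{-1}\sum_{w\in W^S}\Psi(w\nu,Z).
$$
Write $Z=Z'+Z''$, where $Z'=\sum_{\alpha\notin S}s_\alpha\omega_\alpha$ and $Z''=\sum_{\alpha\in S}s_\alpha\omega_\alpha$. On $\mathfrak a^+$ we have an expansion
$$
\Psi_S(\nu,Z)=e^{-\langle\nu+\rho,Z''\rangle}\sum_{\beta\in\mathbb NS}q_\beta(\nu,Z')\,e^{-\beta(Z'')}.
\tag{5.4}
$$

**Lemma 5.2.** *There are $C,\epsilon>0$ such that*
$$
|q_\beta(\nu,Z')|\le Ce^{C|\nu|}\,e^{\beta(\omega_S)/2}
$$
*for all $\beta\in\mathbb NS$, all $\nu\in T_{S,\epsilon}$, and all $Z'$ whose coordinates satisfy $0<s_\alpha\le1$.*

*Proof.* For $S=\Delta$ this follows from (5.3), so let $S\ne\Delta$. By Cauchy's inequalities it suffices to bound $e^{\langle\nu+\rho,Z''\rangle}\Psi_S(\nu,Z)$ by $Ce^{C|\nu|}$, for complex $Z''$ with $\operatorname{Re}s_\alpha\ge1/2$ ($\alpha\in S$). By continuity we may assume that $\nu$ is generic.

Put $\omega'=\omega_{\Delta\setminus S}$, and fix $\delta>0$ with $3\delta\,\alpha(\omega')\le1/4$ for all $\alpha\in\Sigma^+$. Consider the disc
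$$
Z(z)=Z'+z\omega'+Z'',\qquad|z|<3\delta .
$$
A positive root that does not vanish on $\mathfrak a_S$ has real part at least $1/4$ on this disc. Any other positive root has the form $\alpha(Z(z))=\alpha(\omega')(z-z_\alpha)$, where $z_\alpha<0$ is independent of $Z''$. Its imaginary part is at most $1/4$ in modulus. So the elements of $\mathcal R$ have poles on the disc only at the points $z_\alpha$.

Choose $\varrho\in[\delta,2\delta]$ at distance at least $\delta/(2|\Sigma|)$ from every $|z_\alpha|$. Each element of $\mathcal R$ is then bounded on the circle $|z|=\varrho$, uniformly in $Z'$ and $Z''$.

We first estimate on this circle. Let $(b_k)$ be a homogeneous basis of $\operatorname{Sym}(\mathfrak a)$ over its $W$-invariants. Each homogeneous invariant is the leading part of a radial operator whose lower order coefficients lie in $\mathcal R$. Let $\Phi$ solve the radial equations of $\varphi_{-\nu}$. Induction on the degree of $b\in\operatorname{Sym}(\mathfrak a)$ gives
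$$
\partial(b)\Phi=\sum_kB_k(\nu)\,\partial(b_k)\Phi,
$$
where $B_k$ is a polynomial in $\nu$ of degree at most $\deg b-\deg b_k$, with coefficients in $\mathcal R$. Consequently the vector with components
$$
(1+|\nu|)^{-\deg b_k}\,e^{\langle w\nu+\rho,Z''\rangle}\,(\partial(b_k)\Phi_{w\nu})(Z(z))
\tag{5.5}
$$
satisfies a linear differential equation in $z$, whose matrix is $O(1+|\nu|)$ on the circle. It continues along every path in the disc that avoids the $z_\alpha$. It remains holomorphic in the variables $e^{-s_\alpha}$, $\alpha\in S$, because the equation and the initial values are holomorphic in them.

For $w\in W^S$, (5.3) bounds (5.5) by $Ce^{C|\nu|}$ at $z=\varrho$. Gronwall's inequality gives a bound of the same form along one turn of the circle. Hence the continuation of $e^{\langle\nu+\rho,Z''\rangle}\Psi_S(\nu,Z(z))$ satisfies the required estimate on the circle.

It remains to show that this function is holomorphic on the whole disc. By (5.1), the sum
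$$
\sum_{w\in W^S\backslash W}\Psi_S(w\nu,Z(z))
\tag{5.6}
$$
is a constant multiple of $(\varphi_{-\nu})_{u,u'}(Z(z))$. For real $Z''$ the latter is real analytic on the real diameter of the disc. By the above it also continues to the two open half discs. It is therefore holomorphic on the disc.

Thus (5.6) has no monodromy and no negative Laurent coefficients at the points $z_\alpha$. This holds for real $Z''$, hence for complex $Z''$. Since $\nu$ is generic, the terms of (5.6) transform by distinct characters under the translations $Z''\mapsto Z''+2\pi i\omega_\alpha$, $\alpha\in S$. So each term separately has no monodromy and no negative Laurent coefficients. The maximum principle now yields the estimate at $z=0$. $\square$

## 6. Integration over a chamber

Let $\mathcal M$ be the space of functions on $(0,\infty)$ of the form
$$
t\mapsto\int_{\mathbb R}e^{tE}\,dm(E),
$$
where $m$ is a complex Radon measure for which all these integrals converge absolutely. The function determines $m$, so we may speak of its *atoms*. Let $\mathcal N\subset\mathcal M$ be the subspace of functions without atoms. Then $\mathcal M$ is an algebra and $\mathcal N$ is an ideal.

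We write $\zeta_S$ for the orthogonal projection of $\zeta\in\mathfrak a$ onto $\mathfrak a_S$. It is a standard property of Weyl chambers that $\zeta\in C_\Delta$ implies $\zeta_S\in C_S$. For $\zeta\in C_S$, let $\gamma_S(\zeta,t)$ be the standard Gaussian measure of $C_S-\sqrt{2t}\,\zeta$ in $\mathfrak a_S$.

**Lemma 6.1.** *The function $\gamma_S(\zeta,\cdot)$ differs from the constant $\lim_{t\to\infty}\gamma_S(\zeta,t)$ by an element of $\mathcal N$, whose measure is supported in $(-\infty,0]$.*

*Proof.* We use induction on $|S|$, starting from $\gamma_\varnothing=1$. Let $d_\alpha$ be the distance from $\zeta$ to $\mathfrak a_{S\setminus\alpha}$. Differentiation of the moving facets gives
$$
\frac{d}{dt}\gamma_S(\zeta,t)=\sum_{\alpha\in S}\frac{d_\alpha\,e^{-td_\alpha^2}}{\sqrt{4\pi t}}\;\gamma_{S\setminus\alpha}(\zeta_{S\setminus\alpha},t).
$$
The function $t^{-1/2}$ comes from a density on $(-\infty,0)$, and the terms with $d_\alpha=0$ vanish. The right-hand side therefore comes from an atomless measure $m$ supported in $(-\infty,-a]$, for some $a>0$. The measure $E^{-1}dm(E)$ has the required properties. $\square$

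On the spaces $\eta+i\mathfrak a$, let $d\nu$ be Lebesgue measure divided by $(2\pi)^{\dim\mathfrak a}$. For $g\in\mathcal O_S$ and $\zeta\in\mathfrak a$ we put
$$
I_S(g,\zeta)(t)=\int_{\eta+i\mathfrak a}\frac{e^{t\langle\nu,\nu\rangle}\,g(\nu)}{\prod_{\alpha\in S}\langle\nu-\zeta,\omega_\alpha\rangle}\,d\nu .
$$
Here $\eta\in C_S$ satisfies $\langle\eta-\zeta,\omega_\alpha\rangle>0$ for all $\alpha\in S$. Such $\eta$ form a nonempty convex set, and by Cauchy's theorem the choice is immaterial. Let $\mathrm v$ be the volume of the parallelepiped spanned by all the $\omega_\alpha$.

**Lemma 6.2.** *If $S\ne\Delta$ or $\zeta\notin C_\Delta$, then $I_S(g,\zeta)\in\mathcal N$. If $\zeta\in C_\Delta$, then*
$$
I_\Delta(g,\zeta)(t)\equiv\mathrm v^{-1}g(\zeta)\,e^{t|\zeta|^2}\lim_{s\to\infty}\gamma_\Delta(\zeta,s)\pmod{\mathcal N}.
$$
*The limit equals $1$ for $\zeta\in\mathfrak a^+$.*

*Proof.* We use induction on $|S|$. For $S=\varnothing$ we take $\eta=0$ and pass to polar coordinates.

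Let $S\neq\varnothing$. Suppose first that
$$
g(\nu)=\sum_{\alpha\in S}\langle\nu-\zeta,\omega_\alpha\rangle\,g_\alpha(\nu),\qquad g_\alpha\in\mathcal O_S .
\tag{6.1}
$$
In the term with index $\alpha$ one pole cancels, and we may move $\eta$ within $C_S$ to $C_{S\setminus\alpha}$. Hence $I_S(g,\zeta)=\sum_\alpha I_{S\setminus\alpha}(g_\alpha,\zeta)$, which lies in $\mathcal N$ by induction.

If $\zeta_S\notin C_S$, there is $Y\in\mathfrak a_S$ with $\operatorname{Re}\langle\nu-\zeta,Y\rangle\ge1$ on some $T_{S,\epsilon}$. Multiplying and dividing by $\langle\nu-\zeta,Y\rangle$, we see that every $g$ has the form (6.1).

Now let $\zeta_S\in C_S$, and write $\nu=\nu_S+iy$ with $y\perp\mathfrak a_S$. Integrate the derivative of $g$ along the segment from $\zeta_S+iy$ to $\nu$. This shows that $g(\nu)-g(\zeta_S+iy)$ has the form (6.1), after a reduction of $\epsilon$. So we may replace $g(\nu)$ by $g(\zeta_S+iy)$, and the integral splits as a product.

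Up to a constant, the reciprocal of the denominator is $\int_{C_S}e^{-\langle\nu-\zeta,Z\rangle}dZ$. After the Gaussian integration in $\nu_S$ we obtain a constant multiple of
$$
e^{t|\zeta_S|^2}\,\gamma_S(\zeta_S,t)\int_{\mathfrak a_S^\perp}e^{-t|y|^2}g(\zeta_S+iy)\,dy .
$$
If $S\ne\Delta$, the last integral belongs to the ideal $\mathcal N$. If $S=\Delta$, it equals $g(\zeta)$ and the constant is $\mathrm v^{-1}$. In both cases Lemma 6.1 completes the proof. $\square$

Let $p_t$ be the $K^d$-biinvariant convolution kernel of $e^{t\Omega}$ on $X^d$. It satisfies Gaussian upper bounds, and all its derivatives decay faster than any exponential (see [An]). By the spherical inversion formula and (5.1),
$$
(p_t)_{u,u'}(Z)=\frac1\kappa\int_{i\mathfrak a}e^{t\langle\nu,\nu\rangle}\,\Psi(\nu,Z)\,d\nu\qquad(Z\in\mathfrak a^+).
\tag{6.2}
$$

**Proposition 6.3.** *Let $\xi\in\mathfrak a$. Then, modulo $\mathcal N$,*
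$$
\int_{\mathfrak a^+}(p_t)_{u,u'}(Z)\,e^{\langle\xi,Z\rangle}\,dZ\ \equiv
\sum_{\substack{\lambda\in\mathfrak a^+,\ \beta\in\mathbb N\Delta\\ \lambda+\rho+\beta=\xi}}
\frac{\Gamma_\beta^{u,u'}(\lambda)}{\kappa\,c(\lambda)}\;e^{t|\lambda|^2}.
$$

*Proof.* We partition $\mathfrak a^+$ into the sets
$$
\mathfrak a^+(S)=\{Z\mid s_\alpha>1\ (\alpha\in S),\ \ 0<s_\alpha\le1\ (\alpha\notin S)\},\qquad S\subset\Delta .
$$
Fix $S$ and put $\zeta_\beta=\xi-\rho-\beta$. In (6.2) we may replace $\Psi$ by $\Psi_S$. We then shift the contour to $\eta+i\mathfrak a$, where $\eta\in C_S$ and $\langle\eta-\zeta_0,\omega_\alpha\rangle>0$ for $\alpha\in S$.

Insert (5.4) and integrate over $\mathfrak a^+(S)$. By Lemma 5.2 all sums and integrals converge absolutely. The result is
$$
\frac{\mathrm v}{\kappa}\sum_{\beta\in\mathbb NS}I_S(g_\beta,\zeta_\beta),
\qquad
g_\beta(\nu)=e^{-\langle\nu-\zeta_\beta,\omega_S\rangle}\int_{(0,1]^{\Delta\setminus S}}q_\beta(\nu,Z')\,e^{\langle\xi,Z'\rangle}\,ds .
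\tag{6.3}
$$
On a fixed $T_{S,\epsilon}$ we have $|g_\beta(\nu)|\le Ce^{C|\nu|}e^{-\beta(\omega_S)/2}$.

Let $S(\beta)$ be the set of $\alpha\in S$ with $\langle\zeta_\beta,\omega_\alpha\rangle>-2$. For $\alpha\in S\setminus S(\beta)$ and small $\epsilon$, the factor $\langle\nu-\zeta_\beta,\omega_\alpha\rangle$ has modulus at least $1$ on $T_{S,\epsilon}$. We absorb these factors into $g_\beta$.

Group the indices $\beta$ according to the set $S'=S(\beta)$ and the integers $\beta(\omega_\alpha)$, $\alpha\in S'$. There are finitely many groups. By the estimate for $g_\beta$, the sum over one group has the form $I_{S'}(g,\zeta)$ with $g\in\mathcal O_S$; here we move $\eta$ to $C_{S'}$ as in the preceding proof.

By Lemma 6.2, only groups with $S'=S=\Delta$ can contribute modulo $\mathcal N$. Each such group consists of a single $\beta$, and it contributes only if $\zeta_\beta\in C_\Delta$. In that case
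$$
g_\beta(\zeta_\beta)=\Gamma_\beta^{u,u'}(\zeta_\beta)/c(\zeta_\beta).
$$
This vanishes when $\zeta_\beta$ lies on the boundary of the chamber. The remaining terms give the asserted sum. $\square$

## 7. The heat kernel and its point spectrum

The operator $\Omega$ is essentially self-adjoint on $C_c^\infty(X:\tau)$, by [Ba]. We denote its closure by the same symbol. It is bounded from above, because the $\mathfrak p$-part of the Casimir operator is negative and the $\mathfrak k$-part is bounded on $L^2(X:\tau)$.

**Lemma 7.1.** *The kernel of $e^{t\Omega}$ on $L^2(X:\tau)$ is the restriction to $X_0\times X_0$ of*
$$
\mathcal P_t(xo,yo)=\int_{H^d}p_t(x^{-1}hy)\,\tau(h)\,dh\qquad(x,y\in G^d).
$$

*Proof.* Consider the Hilbert space of functions $F:G^d\to V_\tau$ with $F(hx)=\tau(h)F(x)$ and
$$
\|F\|^2=\int_{K^d}\int_{\mathfrak s}|F(\exp Y\,k)|^2\,j(Y)\,dY\,dk<\infty .
$$
The map $f\mapsto f^d$ identifies $L^2(X:\tau)$ with its right $K^d$-fixed vectors. The measure $j(Y)\,dY\,dk$ is the invariant measure on $H^d\backslash G^d$.

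Write $x=h\exp Y\,k$ and $xg=h'\exp Y'\,k'$. Then $ho$ and $h'o$ are the nearest points to $xo$ and $xgo$ on the convex submanifold $H^d/L$ of $X^d$. Hence $d(ho,h'o)\le d(o,go)$, so that $\|\tau(h^{-1}h')\|\le e^{Cd(o,go)}$. Right translation is therefore a continuous representation $R$ of $G^d$, with $\|R(g)\|\le e^{Cd(o,go)}$.

In view of the Gaussian bounds, $R(p_t)$ is a strongly continuous semigroup on $L^2(X:\tau)$. Its generator is closed and agrees with $\Omega$ on $C_c^\infty(X:\tau)$. It thus extends the closure $\Omega$, which is itself a generator, and so the two coincide. Finally, the integration formula for $X^d\simeq H^d\times_L\mathfrak s$ shows that $R(p_t)$ has the kernel $\mathcal P_t$. $\square$

For a smooth function $F$ on $X^d\times X^d$, let $[F]_n$ denote its $n$-jet at $(o,o)$. The notions of Section 6 are applied componentwise to functions with values in a space of jets.

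**Lemma 7.2.** *Let $\Pi_E$ be the orthogonal projection of $L^2(X:\tau)$ onto $\ker(\Omega-E)$. Its kernel has a real analytic extension $\Pi_E(x,y)$ to $X^d\times X^d$, with $\Pi_E(hx,y)=\tau(h)\Pi_E(x,y)$, such that the following holds. For every $n$ the function $t\mapsto[\mathcal P_t]_n$ belongs to $\mathcal M$, and its atom at $E$ is $[\Pi_E]_n$.*

*Proof.* For $s>0$ and $x\in X^d$ put $A_s(x)f=(e^{s\Omega}f)^d(x)$. By elliptic regularity on $X^d$, this is a bounded operator $L^2(X:\tau)\to V_\tau$ that depends smoothly on $x$. For $t>2s$ we have
$$
\mathcal P_t(x,y)=A_s(x)\,e^{(t-2s)\Omega}\,A_s(\sigma\theta y)^* .
$$
Indeed, the two sides agree on $X_0\times X_0$ by Lemma 7.1, and they transform in the same way under $H^d\times H^d$.

Insert the spectral resolution of $\Omega$ and take jets. The resulting measure is independent of $s$, and its atom at $E$ is the jet of
$$
\Pi_E(x,y):=e^{-2sE}A_s(x)\,\Pi_E\,A_s(\sigma\theta y)^* .
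$$
This function extends the kernel of $\Pi_E$. It is an eigenfunction of the Laplacian of $X^d$ in each variable, hence real analytic. $\square$

**Proposition 7.3.** *For every $E\in\mathbb R$,*
$$
\Pi_E(x,y)=\sum_{\lambda\in\Lambda,\ |\lambda|^2=E}\mathcal K_\lambda(x,y)\qquad(x,y\in X^d).
$$

*Proof.* By polar coordinates on $H^d$ and (3.1),
$$
\mathcal P_t(x,y)=\kappa_c\sum_{\mathfrak a^+\subset\mathfrak a_c^+}\sum_\xi\int_{L\times L}
B_t^{\mathfrak a^+,\xi}(k^{-1}x,l^{-1}y)\;\tau(k)\,\tau_\xi\,\tau(l)^{-1}\,dk\,dl,
$$
where
$$
B_t^{\mathfrak a^+,\xi}(xo,yo)=\int_{\mathfrak a^+}p_t(x^{-1}\exp Z\,y)\,e^{\langle\xi,Z\rangle}\,dZ .
$$
Proposition 6.3 and Lemma 5.1 give
$$
[B_t^{\mathfrak a^+,\xi}]_n\equiv\sum_{\lambda\in\mathfrak a^+,\ \lambda+\rho+\beta=\xi}\frac{e^{t|\lambda|^2}}{\kappa\,c(\lambda)}\,[Q_{\lambda,\beta}]_n\pmod{\mathcal N}.
$$
Since $L$ fixes $o$, the integration over $L\times L$ induces a linear map between finite dimensional spaces of jets. Hence
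$$
[\mathcal P_t]_n\equiv\sum_{\lambda\in\Lambda}e^{t|\lambda|^2}\,[\mathcal K_\lambda]_n\pmod{\mathcal N}.
$$
Comparing atoms with Lemma 7.2, we find that the two sides of the asserted identity have the same jets of all orders. Both sides are real analytic. $\square$

*Proof of Theorem 3.3.* The elements of $\mathcal V_\lambda$ are Poisson transforms of distributions supported at the base point. Hence $\mathcal K_\lambda(\cdot,y)v\in\mathcal E_\lambda\otimes V_\tau$ for all $y\in X^d$ and $v\in V_\tau$.

By Proposition 7.3, the sum of these functions over $|\lambda|^2=E$ is $H^d$-equivariant. By Lemma 2.1, so is each term. This proves the last assertion of the theorem. It also shows that $\mathcal K_\lambda(\cdot,y)v$ is the dual of an element of $\mathcal H_\lambda(\tau)$.

By Theorem 2.2 and essential self-adjointness, $\mathcal H_\lambda(\tau)\subset\ker(\Omega-|\lambda|^2)$. The space $\mathcal H_\lambda(\tau)$ is finite dimensional, being a space of $\tau$-spherical joint eigenfunctions [Ba].

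The isometry $\theta$ fixes $e_\lambda$. It therefore preserves each $\mathcal V_{\lambda,\beta}$ and the form of Lemma 3.1. As $\sigma=\theta$ on $X_0$, the function $Q_{\lambda,\beta}$ is real and symmetric on $X_0\times X_0$. Since the $\tau_\xi$ are Hermitian,
$$
\mathcal K_\lambda(y,x)=\mathcal K_\lambda(x,y)^*\qquad(x,y\in X_0).
$$
So $\mathcal K_\lambda$ is the kernel of a self-adjoint operator $T_\lambda$ with range in $\mathcal H_\lambda(\tau)$, and $\sum_{|\lambda|^2=E}T_\lambda=\Pi_E$.

Let $f\in\mathcal H_{\lambda'}(\tau)$ with $|\lambda'|^2=E$. Then $f=\sum_{|\lambda|^2=E}T_\lambda f$. By Lemma 2.1, $T_{\lambda'}f=f$ and the other terms vanish. Thus $T_{\lambda'}$ is the orthogonal projection onto $\mathcal H_{\lambda'}(\tau)$, and the spaces with the same $E$ are mutually orthogonal. Spaces with different $E$ are orthogonal because $\Omega$ is self-adjoint. $\square$

## 8. Norms, and the group as a symmetric space

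Let $\tau$ be irreducible. For $f,f'\in L^2(X:\tau)$ and $v,v'\in V_\tau$, Schur orthogonality gives
$$
\int_X\langle f(x),v\rangle\,\overline{\langle f'(x),v'\rangle}\,dx=\frac{\langle f,f'\rangle\,\langle v',v\rangle}{\dim\tau}.
\tag{8.1}
$$

*Proof of Theorem 4.1.* The exponents in (3.1) lie in $\mu+2\rho_c-\mathbb N\Sigma_c^+$, and $\mu+2\rho_c=\lambda+\rho$. So only $\beta=0$ contributes to $\mathcal K_\lambda$, and $\tau_{\lambda+\rho}$ is the orthogonal projection onto the weight space of $\mu$.

By the Cartan–Helgason theorem this space is spanned by one unit vector $v_\mu$. Moreover, $|\langle v_\mu,v_L\rangle|^2=c_c(\mu+\rho_c)$, this being the leading coefficient of the spherical function $\chi_\tau$; see [He1], Ch. V, §4. On $X_0\times X_0$ we thus have
$$
\mathcal K_\lambda(x,y)=\frac{\kappa_c}{\kappa\,c(\lambda)}\,F(x)F(y)^*,\qquad
F(x)=\int_Le_\lambda(k^{-1}x)\,\tau(k)v_\mu\,dk .
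$$
As $F(o)\neq0$, Theorem 3.3 shows that $F=f^d$ for a nonzero $f\in\mathcal H_\lambda(\tau)$, and that $\|f\|^2=\kappa\,c(\lambda)/\kappa_c$. Now $\langle f,v_L\rangle=\langle v_\mu,v_L\rangle\,\psi_\lambda$, and the result follows from (8.1). $\square$

*Proof of Theorem 4.2.* By (8.1) and Theorem 3.3, the left-hand side equals $\dim\tau\cdot\operatorname{tr}\mathcal K_\lambda(o,o)$. Lemma 5.1 gives $Q_{\lambda,\beta}(o,o)=\Gamma_\beta(\lambda)$. Since $V_\tau^L=\mathbb Cv_L$, we obtain
$$
\operatorname{tr}\mathcal K_\lambda(o,o)=\frac{\kappa_c}{\kappa\,c(\lambda)}\sum_\beta\Gamma_\beta(\lambda)\,\langle\tau_{\lambda+\rho+\beta}\,v_L,v_L\rangle .
$$
The sum is the stated constant term. For the last assertion, note that a nonzero $\mathfrak g$-module of analytic functions on $X$ contains a function that does not vanish at $o$. Only $K$-types with an $L$-fixed vector can contribute to this value. $\square$

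**Remark 8.1.** We illustrate Theorem 3.3 in a case where Theorem 4.1 does not apply. Let $X=\mathrm{SO}_e(6,1)/\mathrm{SO}_e(5,1)$, with the root of length one. Then $\mathfrak s=\mathbb R$, $j(s)=\cosh^5s$, $\rho=5/2$ and $\rho_c=2$. For $\lambda=1/2$ the weight $\mu=-1$ is not dominant.

Take $\tau$ trivial, so that only $\beta=1$ contributes. On $X_0$ one finds $Q_{\lambda,1}(s,s')=6f(s)f(s')$, where $f(s)=\sinh s\,\cosh^{-4}s$. Also $\kappa_c=\pi^2/6$ and $\kappa\,c(\lambda)=\pi^3/2$. Hence
$$
\mathcal K_\lambda(s,s')=\tfrac2\pi f(s)f(s'),
$$
in agreement with the elementary integral $\int_{\mathbb R}f^2j\,ds=\pi/2$.

Finally, we view a connected linear semisimple group $G_1$ with a compact Cartan subgroup as a symmetric space for $G=G_1\times G_1$, as in the last section of [BS1]. All multiplicities then equal $2$, and the roots of $G_1$ correspond to the elements $2\alpha$, $\alpha\in\Sigma$. We have
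$$
\frac1{c(\lambda)}=\prod_{\alpha\in\Sigma^+}\frac{\langle\lambda,\alpha\rangle}{\langle\rho,\alpha\rangle},\qquad
\Phi_\lambda=\frac{e^{-\lambda}}{\prod_{\alpha\in\Sigma^+}(e^\alpha-e^{-\alpha})}.
$$
A nonzero $\mathcal H_\lambda$ consists of the matrix coefficients $g\mapsto\langle v,\pi(g)v'\rangle$ of a discrete series representation $\pi$ of $G_1$. Let $d(\pi)$ be its formal degree.

Let $\tau=\delta\otimes\delta^\vee$, with $\delta$ irreducible of highest weight $\mu$. The left-hand side in Theorem 4.2 is then $d(\pi)\,[\pi:\delta^\vee]\dim\delta$, and $\chi_\tau$ is the normalized character of $\delta$. By Weyl's character formula the theorem becomes
$$
d(\pi)\,[\pi:\delta^\vee]=\frac{\kappa_c}{\kappa}\prod_{\alpha\in\Sigma^+}\frac{\langle\lambda,\alpha\rangle}{\langle\rho,\alpha\rangle}\;
\sum_{w\in W_c}\det(w)\,\wp\big(w(\mu+\rho_c)-\lambda-\rho+\rho_c\big),
$$
where $\wp$ is the partition function of the positive noncompact roots of $G_1$. This is the product of Harish-Chandra's formula for the formal degree [HC] and Blattner's formula for the multiplicity [HS].
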